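\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{\bf Unimodular graphs of non-negative Ollivier--Ricci curvature are crystals}
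\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that non-negative Ollivier--Ricci curvature forces periodicity. In any bounded-degree unimodular random graph of non-negative curvature, the Lipschitz harmonic functions define a finite-to-one map onto a periodic subset of a finite-dimensional polyhedral normed space, and the graph distance from any given vertex agrees with the norm up to a bounded additive error. It follows that every large finite graph of bounded degree and non-negative curvature has this structure around most of its vertices. We also deduce exact volume asymptotics and a quenched invariance principle, and we recover the classification of non-negatively curved transitive graphs without Gromov's theorem. The main tool is a discrete analogue of the Cheeger--Gromoll splitting theorem.
\end{abstract}

\section{Introduction}

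The subject of this paper is the shape of bounded-degree graphs whose Ricci curvature, in the sense of Ollivier \cite{Oll09,Oll10}, is non-negative. Much has recently been learned about how fast such graphs can grow. We ask what they look like.

We begin with the definition. All graphs are connected and locally finite, and may have loops and multiple edges. Let $P$ be the Markov operator of the \textbf{lazy random walk} on $G=(V,E)$, which holds with probability $1/2$ and otherwise follows a uniformly chosen edge, and put $\Lip(f)=\sup_{x\sim y}|f(x)-f(y)|$. The graph has \textbf{non-negative Ollivier--Ricci curvature} if
\begin{equation}\label{eq:curv}
\Lip(Pf)\le \Lip(f)\qquad\text{for every }f:V\to\R .
\end{equation}
By Kantorovich duality, this says that for all $x,y$ the measures $P(x,\cdot)$ and $P(y,\cdot)$ have a coupling $(X,Y)$ with $\E\, d(X,Y)\le d(x,y)$. It suffices to check this for neighbours, so the condition is local. The basic examples are Cayley graphs of abelian groups.

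Salez \cite{Salez} showed that bounded-degree graphs satisfying \eqref{eq:curv} cannot be expanders. His method was to pass to Benjamini--Schramm limits, which are \emph{unimodular random rooted graphs} (see Section~\ref{sec:mtp}). Brena, Hutchcroft and M\"unch \cite{BHM} proved polynomial growth for transitive graphs, and a quasi-polynomial bound for unimodular random graphs and for typical vertices of finite graphs. Polynomial growth is now known at every vertex, by work of Bai, Cheng and Hua \cite{BCH} and of Ding, Liu and Zhou \cite{DLZ}; these papers report that a further proof has been announced by Brena, Hutchcroft and M\"unch. Zhao \cite{Zhao} obtained the optimal exponent, and Bai and Cheng \cite{BC} proved volume doubling when there are finitely many triangles.

Growth bounds say little about structure. The existing structure theorems assume either that the graph has two ends \cite{HuaMunch} or that it has many symmetries. The strongest is that a \emph{transitive} graph of non-negative curvature is quasi-isometric to some $\Z^k$. This combines \cite{BHM} with the theorems of Gromov \cite{Gromov} and Trofimov \cite{Trofimov} and with the analysis of nilpotent groups by Brena and Bru\`e \cite{BB}. That route is closed without a group action, since there is no version of Gromov's theorem for general graphs of polynomial growth.

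\medskip

We show that symmetry need not be assumed, because curvature creates it. Let $H$ be the space of Lipschitz harmonic functions on $G$ modulo constants, normed by $\Lip$, and let $\|\cdot\|$ be the dual norm on $H^*$. Given a base vertex $o$, the \textbf{harmonic map} of $G$ is
\[
F:V\to H^*,\qquad F(x)(h)=h(x)-h(o).
\]
It is $1$-Lipschitz, and we measure its failure to be an isometry at $x$ by
\begin{equation}\label{eq:rho}
\rho(x)=\sup_{y\in V}\bigl(d(x,y)-\|F(y)-F(x)\|\bigr)\in[0,\infty].
\end{equation}
We call $G$ a \textbf{crystal of dimension $k\ge1$} if $\dim H=k$ and the following hold.
\begin{enumerate}
\item[(C1)] The unit ball of $H^*$ is a polytope. For each of its extreme points $e$, \emph{every} vertex $x$ has a neighbour $y$ with $F(y)-F(x)=e$.
\item[(C2)] The extreme points generate a lattice $\Lambda\subseteq H^*$, the image $F(V)$ is a finite union of cosets of $\Lambda$, and every fibre of $F$ is finite.
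\item[(C3)] $\rho(x)<\infty$ for every vertex $x$.
\end{enumerate}
The crystals of dimension $0$ are the finite graphs. Since a symmetric polytope of dimension $k$ has at least $2k$ extreme points, the dimension of a crystal is at most half its minimum degree.

\begin{theorem}\label{thm:main}
Let $(G,o)$ be a unimodular random rooted graph of bounded degree and non-negative Ollivier--Ricci curvature. Then $G$ is almost surely a crystal.
\end{theorem}

The conclusion is exact rather than asymptotic. The lattice $\Lambda\cong\Z^k$ acts freely on the set of fibres with finitely many orbits, although $G$ need not have any non-trivial automorphism. The balls around a vertex are preimages of dilates of a fixed rational polytope, up to an error in the radius that does not grow. This has the following consequences for the volume and the random walk.

\begin{corollary}\label{cor:walk}
In the setting of Theorem~\ref{thm:main}, let $k$ be the dimension of $G$. Almost surely, the following hold for every vertex $x$.
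\begin{enumerate}
\item $r^{-k}\,\#B(x,r)$ converges to a positive finite limit as $r\to\infty$.
\item $\bigl(\mathbf E_x\, d(X_0,X_n)^2\bigr)^{1/2}\le \sqrt{kn/2}+\rho(x)$ for every $n\ge0$.
\item Under $\mathbf P_x$, the process $(n^{-1/2}F(X_{\lfloor nt\rfloor}))_{t\ge0}$ converges in law to a non-degenerate Brownian motion on $H^*$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Structural consequences.}
Theorem~\ref{thm:main} yields a regularity lemma for arbitrary non-negatively curved graphs, with no randomness or homogeneity in the hypotheses. We write $\partial A$ for the edge boundary of $A$.

\begin{theorem}\label{thm:finite}
For every $D\in\N$, $\eps>0$ and function $R:\N\to\N$ there exists $M$ with the following property. Let $G$ be a graph of non-negative Ollivier--Ricci curvature with degrees at most $D$, and let $A$ be a finite non-empty set of vertices with $\#\partial A\le \#A/M$. Then there exists $m\le M$ such that, for all but $\eps\,\#A$ vertices $x\in A$, the rooted ball $B(x,R(m))$ is isomorphic to the ball of the same radius around a vertex $x'$ of a crystal with $\rho(x')\le m$.
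\end{theorem}

The function $R$ may grow arbitrarily fast, so the crystalline structure is seen on scales far larger than its error. If $G$ is finite we may take $A=V$. If $G$ is infinite then, by polynomial growth, we may take $A=B(o,r)$ for any $o$ and a density-one set of radii $r$.

For transitive graphs we obtain the classification of \cite{BHM,BB}, with an additive error and the optimal dimension bound, by an argument that uses neither Gromov's theorem nor nilpotent groups.

\begin{corollary}\label{cor:transitive}
If $G$ is a transitive graph of degree $D$ and non-negative Ollivier--Ricci curvature, then for some $C$ its harmonic map is a $(1,C)$-quasi-isometry to a polyhedral normed space of dimension at most $D/2$. If $G$ is a Cayley graph of a group $\Gamma$, then $\Gamma$ is virtually abelian.
\end{corollary}

\begin{remark}[Sharpness]
Every symmetric polytope whose extreme points generate a lattice occurs, as one sees from the Cayley graph of that lattice with those generators. Unimodularity cannot be dropped from Theorem~\ref{thm:main}, as the half-line shows. Nor need $G$ itself be periodic: adding a loop at each point of a Bernoulli random subset of $\Z$ preserves non-negative curvature.
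\end{remark}

\begin{remark}[What is not proved]
We show that $\rho$ is finite and grows sublinearly, but not that it is bounded, so outside the transitive case we do not claim that $F$ is a quasi-isometry. We also do not settle the conjectures that diffusivity \cite{BHM} and volume doubling \cite{BCH} hold uniformly at all vertices and scales of an arbitrary bounded-degree graph of non-negative curvature.
\end{remark}

\noindent\textbf{About the proof.}
The overall plan follows Cheeger and Gromoll \cite{CG}: find a line, split it off, and repeat. Lines in graphs need not split, so the line must be chosen with care. There are three main steps.
\begin{enumerate}
\item We choose a Busemann function whose Laplacian is nearly as negative as possible. The set where this happens has finite cross-sections far along the ray, and mass transport shows that it is a two-ended line along which the random walk contracts nothing. Here we use a device from the proofs of polynomial growth in \cite[Section~3]{BCH} and \cite{DLZ}: lowering a Lipschitz function by one on a forward-closed set keeps it Lipschitz and lowers its Laplacian at adjacent vertices by a definite amount.
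\item Optimal couplings carry this line to a foliation of the whole graph. Only boundedly many foliations arise in this way, so one can be chosen invariantly. The space of leaves is again unimodular and non-negatively curved, and has smaller degree (Theorem~\ref{thm:split}). Induction gives a \emph{proper} Lipschitz harmonic map to a Euclidean space.
\item Using the Hopf--Lax semigroup, we show that a harmonic function with stationary gradient attains its Lipschitz constant at every vertex. Statements of this kind were proved for two-ended graphs by Hua and M\"unch \cite{HuaMunch} and for covers of finite graphs by Hehl and M\"unch \cite{HehlMunch}, who used theirs to bound the first Betti number in terms of the minimum degree. In our setting it is not clear in advance that the constant is attained anywhere. Together with properness, this step gives periodicity.
\end{enumerate}

\noindent\textbf{Notation.}
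We write $\Delta=P-I$ and $\nabla f(x,y)=f(y)-f(x)$, and let $N[x]$ consist of $x$ and its neighbours. The symbols $\P,\E$ refer to the random graph or to a coupling, and $\mathbf P_x,\mathbf E_x$ to the walk on a fixed graph.

\section{Background and preliminary estimates}

\subsection{Networks and couplings}

Our induction leaves the class of unweighted graphs. A \textbf{network} is a countable set $V$ with symmetric conductances $c:V^2\to[0,\infty)$, such that the graph in which $x\sim y$ when $x\neq y$ and $c(x,y)>0$ is connected. We put $\pi(x)=\sum_yc(x,y)$ and $P(x,y)=c(x,y)/\pi(x)$, and $d$ is the unweighted graph distance. Fix $\delta\in(0,1/2]$. A network is \textbf{admissible} if it satisfies \eqref{eq:curv} and
\[
1\le\pi(x)<\infty,\qquad P(x,x)\ge1/2,\qquad P(x,y)\ge\delta\quad\text{for all $x$ and all }y\sim x.
\]
Each vertex then has at most $1/\delta$ neighbours. A non-negatively curved graph with degrees at most $D$ is admissible with $\pi=\deg$ and $\delta=1/(2D)$.

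The following coupling estimate is known \cite{Salez,MS}. We include the short proof in the form we need.

\begin{lemma}\label{lem:coupling}
On an admissible network there is a Markovian coupling of the walks from $x$ and $y$ which stay together after their meeting time $\tau$, and for which $\P(\tau>n)\le C(\delta)\,d(x,y)/\sqrt n$. In particular, $\|P^n(x,\cdot)-P^n(y,\cdot)\|_{\mathrm{TV}}\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
For $x\ne y$, choose among the optimal couplings of one step one that maximizes the probability that the distance decreases. Suppose this probability is less than $\delta$, and let $z\sim x$ be closer to $y$ than $x$ is. Then the coupling has atoms $(z,y')$ and $(x',y)$, each a pair at distance at least $d(x,y)$. Since $d(z,y)+d(x',y')\le d(z,y')+d(x',y)$, moving a little mass from these atoms to $(z,y)$ and $(x',y')$ contradicts the choice of coupling.

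Iterating, $Z_n=d(X_n,Y_n)$ is a supermartingale with steps of size at most $2$, which decreases with probability at least $\delta$ whenever it is positive. Let $r=\sqrt n$, assume as we may that $Z_0<r$, and let $\sigma$ be the exit time of $Z$ from $(0,r)$. Before time $\sigma$, the process $(r+2-Z_j)^2$ increases by at least $\delta$ in conditional expectation at each step, so $\delta\,\E\sigma\le2(r+2)Z_0$. Hence $\P(\tau>n)\le \E\sigma/n+Z_0/r\le C(\delta)Z_0/\sqrt n$.
\end{proof}

\subsection{Unimodularity and the mass-transport principle}\label{sec:mtp}

A random rooted network $(G,o)$, possibly carrying marks, is \textbf{unimodular} if
\[
\E\sum_{x\in V}\varphi(G,o,x)=\E\sum_{x\in V}\varphi(G,x,o)
\]
for every non-negative measurable function $\varphi$ of isomorphism classes of doubly rooted marked networks. We always require $\E\pi(o)<\infty$. An object is \textbf{equivariant} if it is a measurable function of the marked network that commutes with isomorphisms and does not depend on the root. To \textbf{add a marking} is to sample new marks from an equivariant conditional law, which preserves unimodularity.

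We use the following facts from Aldous and Lyons \cite[Sections 2 and 4]{AL}. It suffices to check the mass-transport principle for $\varphi$ supported on pairs of neighbours. A property that holds almost surely at the root holds almost surely at every vertex. Every unimodular law is a mixture of ergodic ones, under which quantities that do not depend on the root are deterministic. Finally, if an ergodic law is biased by $\pi(o)$, then the network seen from the random walk is a stationary ergodic sequence.

\begin{lemma}\label{lem:nofinite}
Let $(S_i)$ be an equivariant family of infinite sets of vertices such that each vertex lies in at most $M$ of them, where $M$ is a constant. If $K_i\subseteq S_i$ are equivariantly chosen finite sets, then almost surely every $K_i$ is empty.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:nofinite}]
Whenever $x\in S_i$ and $K_i\ne\emptyset$, let $x$ divide a unit of mass equally among $K_i$. Each vertex sends at most $M$, while each vertex of a $K_i$ receives infinite mass.
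\end{proof}

We will twice use the following observation. Suppose that $V$ is equivariantly partitioned into finite blocks, that $Z(x)$ is the block of $x$, and that $T$ is an equivariant permutation of the blocks. For every equivariant $\varphi:V\to[0,\infty]$, mass transport gives
\begin{equation}\label{eq:palm}
\E\Bigl[\frac1{\#Z(o)}\cdot\frac1{\#TZ(o)}\sum_{y\in TZ(o)}\varphi(y)\Bigr]=\E\Bigl[\frac{\varphi(o)}{\#Z(o)}\Bigr].
\end{equation}
That is, the law biased by $1/\#Z(o)$ is invariant under moving the root to a uniform point of $TZ(o)$.

Let $\cH$ be the Hilbert space of square-integrable equivariant functions on directed edges, with inner product $\langle\theta,\theta'\rangle=\E\sum_{y\sim o}c(o,y)\theta(o,y)\theta'(o,y)$. If $f$ is a Lipschitz function with equivariant gradient and $\varphi$ is a bounded equivariant function on $V$, then mass transport gives
\begin{equation}\label{eq:parts}
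\langle\nabla f,\nabla\varphi\rangle=-2\,\E\bigl[\pi(o)\varphi(o)\Delta f(o)\bigr].
\end{equation}

\section{The splitting theorem}

This section proves the following theorem.

\begin{theorem}\label{thm:split}
Let $(G,o)$ be an almost surely infinite, admissible, unimodular network. After adding a marking, there are an equivariant partition of $V$ into \textbf{leaves} and a $1$-Lipschitz harmonic function $h$ with equivariant gradient such that the following hold almost surely.
\begin{enumerate}
\item On each leaf, $h$ takes its values in a coset of $\Z$ and takes each value finitely often. Every vertex $x$ has neighbours in its leaf $[x]$ at which $h$ equals $h(x)+1$ and $h(x)-1$.
\item For each leaf $L$, the probability $P(x,L)$ depends only on $[x]$.
\item The resulting Markov chain on the leaves is the walk on an equivariantly defined admissible network $\overline G$, and the law of $(\overline G,[o])$ has the same null sets as a unimodular law.
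\end{enumerate}
\end{theorem}

\subsection{Minimal Busemann functions}

In this subsection $G$ is a fixed infinite admissible network. For a $1$-Lipschitz function $f$, write $x\le_fy$ if $f(y)-f(x)=d(x,y)$, and call $y$ an \textbf{$f$-successor} of $x$ if in addition $x\sim y$. The \textbf{future} $J_f(x)=\{y:x\le_fy\}$ consists of the vertices reached from $x$ by repeatedly passing to successors. Since $Pf$ is $1$-Lipschitz, we have the Laplacian comparison of M\"unch and Wojciechowski \cite{MW}:
\begin{equation}\label{eq:mono}
x\le_fy\quad\Longrightarrow\quad\Delta f(y)\le\Delta f(x).
\end{equation}
We combine this with two elementary facts about integer-valued functions.
\begin{enumerate}
\item[(F1)] If $f\le g$ and $f(x)=g(x)$, then either $f=g$ on $N[x]$ or $\Delta f(x)\le\Delta g(x)-\delta$.
\item[(F2)] If $f$ is $1$-Lipschitz and $U$ is closed under $f$-successors, then $f-\one_U$ is $1$-Lipschitz.
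\end{enumerate}

A \textbf{ray} is an infinite geodesic $\gamma=(\gamma_n)_{n\ge0}$. Its \textbf{Busemann function} is $b_\gamma(x)=\lim_n(n-d(x,\gamma_n))$, and we identify Busemann functions that differ by a constant. The sequence in the limit is a bounded non-decreasing sequence of integers. Hence:
\begin{enumerate}
\item[(B1)] For every vertex $x$, we have $x\le_{b_\gamma}\gamma_n$ for all large $n$.
\item[(B2)] If $f$ is $1$-Lipschitz and $f(\gamma_n)=b_\gamma(\gamma_n)$ for all large $n$, then $f\ge b_\gamma$.
\end{enumerate}

The first lemma says that a Busemann function with nearly constant Laplacian on the future of $x$ is determined by its gradient at $x$.

\begin{lemma}\label{lem:local}
For each vertex $x$ there are at most $3^{1/\delta}$ Busemann functions $b$ such that $\Delta b>\Delta b(x)-\delta$ on $J_b(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $b,b'$ be two such functions, normalized to vanish at $x$. It suffices to show that they are equal if they agree on $N[x]$. Put $g=\max\{b,b'\}\le d(x,\cdot)$. If $y\in J_b(x)$ then $g(y)=b(y)=d(x,y)$, so \eqref{eq:mono} gives
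\[
\Delta g(y)\le\Delta g(x)=\Delta b(x)<\Delta b(y)+\delta .
\]
By (F1), $g=b$ on $N[y]$. Likewise $g=b'$ on $N[y]$ if $y\in J_{b'}(x)$. Thus a vertex lying in both futures has the same successors for $b$ and $b'$, and by induction $J_b(x)=J_{b'}(x)$. The two functions agree on this set, which contains tails of both defining rays by (B1). So $b=b'$ by (B2).
\end{proof}

Let $\lambda\ge-1$ be the infimum of $\Delta b(x)$ over all Busemann functions $b$ and vertices $x$, and set
\[
S_b=\{x\in V:\Delta b(x)<\lambda+\delta\}.
\]
We call $b$ \textbf{minimal} if $S_b\ne\emptyset$. Minimal Busemann functions exist. By \eqref{eq:mono} the set $S_b$ is closed under $b$-successors, so it is infinite when $b$ is minimal. By Lemma~\ref{lem:local}, each vertex lies in $S_b$ for at most $3^{1/\delta}$ functions $b$.

\begin{lemma}\label{lem:thin}
If $x,x'\in S_b$, then $J_b(x)$ and $J_b(x')$ have finite symmetric difference.
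\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
The two futures have a common point by (B1), so it suffices to show that $J_b(x)\setminus J_b(y)$ is finite when $x\in S_b$ and $y$ is a successor of $x$. Normalize $b(x)=0$. If this set were infinite, K\"onig's lemma would give a ray $\gamma$ from $x$ that avoids $J_b(y)$ and has $b(\gamma_n)=n$. The function $f=b-\one_{J_b(y)}$ is $1$-Lipschitz by (F2), so $b_\gamma\le f$ by (B2), with equality at $x$. Then (F1) gives
\[
\lambda\le\Delta b_\gamma(x)\le\Delta f(x)\le\Delta b(x)-\delta<\lambda,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:top}
If $x\in S_b$, then $b$ is bounded above on $S_b\setminus J_b(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
Put $J=J_b(x)$, $g=b-\one_J$ and $\mu=\inf_J\Delta g$. The function $g$ is $1$-Lipschitz, and $\le_g$ agrees with $\le_b$ on $J$. By \eqref{eq:mono} and Lemma~\ref{lem:thin}, we have $\Delta g<\mu+\delta$ at all but finitely many points of $J$.

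Suppose that $y\in J$ is a $b$-successor of some $p\in S_b\setminus J$. The function $g'=b-\one_{J\cup J_b(p)}$ is $1$-Lipschitz. It equals $g$ on $J$, it is smaller than $g$ at $p$, and by Lemma~\ref{lem:thin} it differs from $g$ at only finitely many vertices. Choosing $z\in J_b(y)$ far from those vertices, we get
\[
\mu\le\Delta g(z)=\Delta g'(z)\le\Delta g'(y)\le\Delta g(y)-\delta .
\]
So there are only finitely many such $y$. By (B1), every point of $S_b\setminus J$ is joined to $J$ by a path of successors, and this path enters $J$ at one of them.
\end{proof}

\subsection{Foliations by lines}

We now return to the random network of Theorem~\ref{thm:split}. The \textbf{levels} of a set are its intersections with the sets $\{b=j\}$, $j\in\Z$.

\begin{lemma}\label{lem:line}
Almost surely, for every minimal $b$, all levels of $S_b$ are finite and non-empty. Moreover, an equivariantly chosen subset of $S_b$ on which $b$ is bounded above is almost surely empty.
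\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
By Lemma~\ref{lem:top}, all high levels of $S_b$ are levels of a future, so they are finite and non-empty. If some level were infinite or empty, there would be a highest such level, and the level just above it would contradict Lemma~\ref{lem:nofinite}. For the second claim, apply Lemma~\ref{lem:nofinite} to the highest non-empty level of the subset.
\end{proof}

Fix a minimal $b$ and write $S=S_b$. Let $\cC_b^r$ be the set of Busemann functions of those rays that stay within distance $r$ of $S$ and along which $b\to+\infty$. Put
\[
\cC_b=\bigcup_{r\ge0}\cC_b^r,\qquad \cD_b=\{P^tb':b'\in\cC_b,\ t=0,1,2,\dots\}.
\]
Then $b\in\cC_b$ by (B1). As the levels of $S$ are finite, $\cC_b$ is the set of Busemann functions of rays staying within bounded distance of $S^+=S\cap\{b\ge0\}$. In particular, $\cD_b$ is determined by any set at finite Hausdorff distance from $S^+$.

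\begin{lemma}\label{lem:flat}
Almost surely, for every minimal $b$ and every $f\in\cD_b$, the function $f-b$ is constant on $S_b$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We first show that $\cC_b^r$ is finite. The sets $A_j=\{z:b(z)=j,\ d(z,S)\le r\}$ are finite. By Lemma~\ref{lem:line}, their smallest size $m$ is attained for arbitrarily large $j$. Each of the rays defining $\cC_b^r$ meets $A_j$ for all large $j$. So among any $m+1$ of these rays, two have infinitely many vertices in common, and those two have the same Busemann function.

Now let $\gamma$ be one of these rays, let $t\ge0$, and consider $\varphi=P^tb_\gamma-b$ on $S$. This function is non-increasing for $\le_b$, since $P^tb_\gamma$ is $1$-Lipschitz. It is also bounded below. Indeed, choose $w_n\in S$ within distance $r$ of $\gamma_n$. For $z\in S$, Lemma~\ref{lem:top} gives $z\le_bw_n$ for large $n$, so that
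\[
d(z,\gamma_n)\le b(w_n)-b(z)+r\le b(\gamma_0)+n+2r-b(z).
\]
Hence $\varphi(z)\ge-b(\gamma_0)-2r-t$. By Lemma~\ref{lem:top} again, $\varphi(z)\to\inf_S\varphi$ as $b(z)\to\infty$.

For $\eps>0$, consider the set of $x\in S$ having a successor at which $P^tb'-b$ is smaller than at $x$ by more than $\eps$, for some $b'\in\cC^r_b$. This set is equivariant. Since $\cC_b^r$ is finite, $b$ is bounded above on it, so it is empty by Lemma~\ref{lem:line}. Thus $\varphi$ does not change on passing to a successor. Any two points of $S$ have intersecting futures, so $\varphi$ is constant.
\end{proof}

Define the set of directed edges
\[
\cE_b=\{(x,y):x\sim y\text{ and }f(y)-f(x)=1\text{ for all }f\in\cD_b\}.
\]
Write $x\preceq y$ if $x\le_fy$ for all $f\in\cD_b$. Equivalently, there is a directed $\cE_b$-path from $x$ to $y$, and then every geodesic from $x$ to $y$ is such a path. The \textbf{leaves} of $\cE_b$ are the connected components of $(V,\cE_b)$, ignoring directions. For $f\in\cD_b$, the function $f-b$ is constant on each leaf, and so is $\Delta f=Pf-f$.

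The key property of $\preceq$ is that optimal couplings preserve it. Let $x\preceq y$ and let $(X,Y)$ be an optimal coupling of $P(x,\cdot)$ and $P(y,\cdot)$. For $f\in\cD_b$ we have $Pf\in\cD_b$, so
\[
d(x,y)=\E[f(Y)-f(X)]\le\E\, d(X,Y)\le d(x,y).
\]
Therefore
\begin{equation}\label{eq:order}
X\preceq Y\text{ almost surely},\qquad\text{and}\qquad\E\, d(X,Y)=d(x,y).
\end{equation}

\begin{lemma}\label{lem:leaves}
Almost surely, the following hold for every minimal $b$.
\begin{enumerate}
\item For each leaf $L$, the probability $P(x,L)$ depends only on the leaf of $x$.
\item $S_b$ is a leaf. Every leaf is at finite Hausdorff distance from $S_b$ and has finite levels.
\item Every vertex has an incoming and an outgoing edge in $\cE_b$.
\item For every $x$, the set $\{y:x\preceq y\}$ contains all sufficiently high levels of the leaf of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
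(1) For $(x,y)\in\cE_b$, the coupled points in \eqref{eq:order} lie in the same leaf.

(2) By Lemma~\ref{lem:flat}, each edge from a point of $S_b$ to a $b$-successor belongs to $\cE_b$, so $S_b$ lies in one leaf. It is the whole leaf because $\Delta b$ is constant on leaves. By (1), if two leaves are adjacent then every vertex of each has a neighbour in the other. Thus any two leaves are at finite Hausdorff distance. The levels of a leaf are finite because those of $S_b$ are and $b$ is Lipschitz.

(3) Every vertex of $S_b$ starts arbitrarily long directed paths. Since the levels of $S_b$ are finite and non-empty, some vertex of $S_b$ also ends arbitrarily long directed paths. Both properties pass to neighbours. Indeed, if $x\preceq y$ and $d(x,y)=n$, then \eqref{eq:order} shows that every neighbour of $x$ starts, and every neighbour of $y$ ends, a directed path of length at least $n-2$.

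(4) Otherwise, (2), (3) and K\"onig's lemma give a directed ray $\gamma$ in the leaf of $x$ that avoids $\{y:x\preceq y\}$. By (2) we have $b_\gamma\in\cC_b$, so every $f\in\cD_b$ differs from $b_\gamma$ by a constant on this leaf. Then (B1) gives $x\preceq\gamma_n$ for large $n$, a contradiction.
\end{proof}

There are usually infinitely many minimal Busemann functions, but they define few foliations.

\begin{lemma}\label{lem:few}
Almost surely, there are at most $3^{1/\delta}$ distinct sets $\cE_b$ as $b$ ranges over the minimal Busemann functions.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Fix a vertex $x$. Given $b$, take a directed $\cE_b$-ray $\gamma$ from $x$ and put $\beta=b_\gamma\in\cC_b$. If $y\in J_\beta(x)$, then by (B1) the vertex $y$ lies on a geodesic from $x$ to some $\gamma_n$, so $x\preceq y$. The converse holds since $\beta\in\cD_b$. Thus
\[
J_\beta(x)=\{y:x\preceq y\}.
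\]
In particular $\Delta\beta$ is constant on $J_\beta(x)$, and Lemma~\ref{lem:local} leaves at most $3^{1/\delta}$ possibilities for $\beta$. By parts (2) and (4) of Lemma~\ref{lem:leaves}, $J_\beta(x)$ is at finite Hausdorff distance from $S_b^+$. So $\beta$ determines $\cD_b$, and hence $\cE_b$.
\end{proof}

\subsection{The harmonic coordinate and the space of leaves}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Choose $\cE$ uniformly from the finitely many sets of Lemma~\ref{lem:few}, and add it as a marking. Its leaves satisfy claim (2) by Lemma~\ref{lem:leaves}.

\medskip\noindent\textbf{The harmonic function.}
Let $\cK$ be the set of $1$-Lipschitz functions $f$ with $\nabla f=1$ on $\cE$. By Lemma~\ref{lem:leaves}, claim (1) holds for every member of $\cK$. This set is non-empty, convex, and closed under adding constants, maxima and pointwise limits. It is also closed under $P$: for $f\in\cK$ and $(x,y)\in\cE$, \eqref{eq:order} gives $Pf(y)-Pf(x)=\E\,d(X,Y)=1$.

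Let $\cK^{\mathrm{eq}}\subseteq\cH$ consist of those $\theta$ that are almost surely the gradient of a member of $\cK$. This set is convex and closed. To see that it is non-empty, define the equivariant functions
\[
f_z=\sup\{f-f(z):f\in\cK\}\in\cK,\qquad g^n_x=\sum_zP^n(x,z)f_z\in\cK,\qquad\theta_n(x,y)=\nabla g_x^n(x,y).
\]
The $\theta_n$ are bounded by $1$. By weak compactness and Mazur's lemma, there are convex combinations of $\{\theta_n:n\ge j\}$ that converge as $j\to\infty$ to some $\theta\in\cH$. Passing to a subsequence, the convergence is almost sure on every edge. On each edge, Lemma~\ref{lem:coupling} gives
\[
|\theta_n(x,y)-\nabla g_o^n(x,y)|\le2\|P^n(x,\cdot)-P^n(o,\cdot)\|_{\mathrm{TV}}\to0.
\]
Thus $\theta$ is a pointwise limit of gradients of members of $\cK$, so $\theta\in\cK^{\mathrm{eq}}$.

Let $\nabla h$ be the element of $\cK^{\mathrm{eq}}$ of least norm. For $\eps\in[0,1]$ we have $h+\eps\Delta h=(1-\eps)h+\eps Ph\in\cK$, and $\Delta h$ is bounded and equivariant. Minimality and \eqref{eq:parts} give
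\[
0\le\langle\nabla h,\nabla\Delta h\rangle=-2\,\E\bigl[\pi(o)(\Delta h(o))^2\bigr].
\]
Hence $h$ is harmonic.

\medskip\noindent\textbf{The quotient network.}
Put $\overline P([x],L)=P(x,L)$. Apply \eqref{eq:palm} with the levels of the leaves as blocks and with $T$ the shift to the next level. Under the biased law, the $\pi$-masses of the successive levels of $[o]$ form a stationary sequence. It is integrable, since $\E[\pi(Z(o))/\#Z(o)]=\E\pi(o)$. Let $b$ be any minimal Busemann function with $\cE_b=\cE$. By Birkhoff's theorem, almost surely the limit
\[
\overline\pi(L)=\lim_{n\to\infty}\frac1n\,\pi\bigl(L\cap\{0\le b<n\}\bigr)\in[1,\infty)
\]
exists for every leaf $L$. It does not depend on the choice of $b$, and its existence implies that the $n$th level of $L$ has mass $o(n)$.

The total conductance from $L\cap\{0\le b<n\}$ to another leaf $L'$ is $\overline P(L,L')\,\pi(L\cap\{0\le b<n\})$. Since $b$ is $1$-Lipschitz, exchanging the roles of $L$ and $L'$ changes this conductance by at most the mass of levels $0$ and $n-1$ of the two leaves. Dividing by $n$ shows that
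\[
\overline c(L,L')=\overline\pi(L)\overline P(L,L')
\]
is symmetric. This defines $\overline G$. It inherits the bounds on transition probabilities. It also inherits \eqref{eq:curv}, since pulling functions back from $\overline G$ to $G$ preserves Lipschitz constants and intertwines $\overline P$ with $P$. So $\overline G$ is admissible.

Finally, bias the law of $(G,o)$ by the positive integrable weight $w=\pi(o)/\overline\pi([o])$. For every non-negative equivariant function $\varphi$ of pairs of leaves,
\[
\E\Bigl[w\sum_L\overline c([o],L)\varphi([o],L)\Bigr]=\E\sum_yc(o,y)\varphi([o],[y]).
\]
By mass transport in $G$, the right side is unchanged when the arguments of $\varphi$ are exchanged. So under the biased law $(\overline G,[o])$ satisfies the mass-transport principle for neighbours, and is therefore unimodular. Also $\E[w\,\overline\pi([o])]=\E\pi(o)<\infty$. This proves (3).
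\end{proof}

\section{Proof of the main theorem for unimodular graphs}

A map from $V$ to a Euclidean space is \textbf{proper} if bounded sets have finite preimages.

\begin{prop}\label{prop:proper}
Let $(G,o)$ be an admissible unimodular network in which each vertex has at most $N$ neighbours. After adding a marking, there is a proper map $\Phi:V\to\R^N$ with equivariant gradient whose coordinates are $1$-Lipschitz and harmonic.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
We use induction on $N$. If $G$ is finite, as it must be when $N\le1$, take $\Phi=0$. Otherwise condition on $G$ being infinite, which preserves unimodularity, and apply Theorem~\ref{thm:split}. Every leaf adjacent to $[x]$ contains a neighbour of $x$, and two neighbours of $x$ lie in $[x]$. So each vertex of $\overline G$ has at most $N-2$ neighbours, and by induction we obtain a marking of $\overline G$ and a map $\overline\Phi$. Pull the marking back to $G$ and set $\Phi(x)=(h(x),\overline\Phi([x]),0)$. This is harmonic by part (2) of Theorem~\ref{thm:split}. A bound on $\Phi(x)$ confines $x$ to finitely many leaves, and to a finite part of each.
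\end{proof}

For the rest of this section, let $(G,o)$ be as in Theorem~\ref{thm:main}, with degrees at most $D$, and let it carry the marking of Proposition~\ref{prop:proper}. By ergodic decomposition we may assume that the marked graph is ergodic. We may also assume that it is infinite.

The linear relations among the coordinates of $\Phi$ modulo constants are deterministic. Keeping a maximal independent set of coordinates gives a proper Lipschitz harmonic map
\[
F:V\to\R^k,\qquad F(o)=0,
\]
with equivariant gradient and $k\ge1$. The formula $\|\xi\|_*=\Lip(\xi\cdot F)$ defines a deterministic norm on $\R^k$. Let $\|\cdot\|$ be its dual norm, let $K$ be the unit ball of $\|\cdot\|$, and define $\rho$ by \eqref{eq:rho}. We first verify (C1)--(C3) for this map. In Section~\ref{sec:identify} we show that it is the harmonic map of $G$, which justifies the notation.

\subsection{Gradients of harmonic functions and periodicity}

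\begin{prop}\label{prop:gradient}
Let $h$ be a harmonic function with equivariant gradient and $\Lip(h)=1$. Then almost surely every vertex $x$ has a neighbour $y$ with $h(y)-h(x)=1$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:gradient}]
For integers $s\ge1$ define
\[
u_s(x)=\max_{y\in V}\Bigl(h(y)-\frac{d(x,y)^2}{2s}\Bigr),\qquad\psi_s=u_s-h .
\]
The function $\psi_s$ is equivariant and $0\le\psi_s\le s/2$. The function $u_s$ is $1$-Lipschitz: if $y$ is a maximizer for $x$ and $x'\sim x$, then some $y'\in N[y]$ has $d(x',y')\le d(x,y)$. Thus $|\nabla\psi_s|\le2$.

\medskip\noindent\emph{Step 1: $\nabla\psi_s\to0$ weakly in $\cH$.}
Let $y$ be a maximizer for $x$, put $r=d(x,y)$, and let $(X,Y)$ be an optimal coupling of one step from $x$ and $y$. Since $\E\,d(X,Y)\le r$ and $|d(X,Y)-r|\le2$, we have $\E\,d(X,Y)^2\le r^2+4$. As $h$ is harmonic,
\[
Pu_s(x)\ge\E\Bigl[h(Y)-\frac{d(X,Y)^2}{2s}\Bigr]\ge u_s(x)-\frac2s .
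\]
So $\Delta\psi_s\ge-2/s$. On the other hand $\E[\pi(o)\Delta\psi_s(o)]=0$, by \eqref{eq:parts} with $\varphi=1$. Hence $\E[\pi(o)|\Delta\psi_s(o)|]\le4D/s$, and
\begin{equation}\label{eq:weak}
|\langle\nabla\psi_s,\nabla\varphi\rangle|\le8D\|\varphi\|_\infty/s
\end{equation}
for every bounded equivariant $\varphi$. The sequence $\nabla\psi_s$ is bounded and lies in the closed span of such gradients $\nabla\varphi$, so it tends weakly to zero.

\medskip\noindent\emph{Step 2: $\E\psi_s(o)/s\to1/2$.}
Let $x'\sim x$, let $y$ be a maximizer for $u_t(x)$, and put $r=d(x,y)$. Using $y$ as a competitor gives
\[
u_t(x)-u_t(x')\le\frac rt+\frac1{2t},\qquad u_{t+1}(x)-u_t(x)\ge\frac{r^2}{2t(t+1)}\ge\frac rt-\frac{t+1}{2t}.
\]
Therefore $\psi_{t+1}(x)-\psi_t(x)\ge h(x)-h(x')-\nabla\psi_t(x,x')-\frac12-\frac1t$. Summing over $1\le t<s$,
\[
\frac{\psi_s(x)}s\ge h(x)-h(x')-\frac12-\frac1s\sum_{t<s}\nabla\psi_t(x,x')-O\Bigl(\frac{\log s}{s}\Bigr).
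\]
Any weak limit point of $\psi_s/s$ in $L^2$ has zero gradient, so it is a constant $a$ by ergodicity. Taking weak limits in the last inequality and using Step 1, we get $a\ge h(x)-h(x')-1/2$ on every edge almost surely. Since $\Lip(h)=1$, we conclude that $a=1/2$.

\medskip\noindent\emph{Step 3: $\nabla\psi_s\to0$ in norm.}
By Step 2, the non-negative function $\varphi_s=s/2-\psi_s$ satisfies $\varphi_s(o)/s\to0$ in probability. For $\eps>0$, \eqref{eq:weak} gives
\[
\langle\nabla\varphi_s,\nabla\min\{\varphi_s,\eps s\}\rangle\le8D\eps .
\]
The product of these two gradients is non-negative on every edge. It equals $(\nabla\psi_s)^2$ on the edges at $o$ when $\varphi_s(o)\le\eps s-2$, an event of probability tending to one. Since $|\nabla\psi_s|\le2$, we obtain $\limsup_s\langle\nabla\psi_s,\nabla\psi_s\rangle\le8D\eps$, and $\eps$ is arbitrary.

\medskip
To finish, let $y$ be a maximizer for $u_s(o)$ and put $r=d(o,y)$. Since $\psi_s(o)\le r-r^2/(2s)$, we have $\varphi_s(o)\ge(s-r)^2/(2s)$, so $r/s\to1$ in probability. If $x$ is the first step of a geodesic from $o$ to $y$, then $u_s(x)-u_s(o)\ge(2r-1)/(2s)$. By Step 3 it follows that $\max_{x\sim o}(h(x)-h(o))\ge1$ almost surely.
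\end{proof}

\begin{prop}\label{prop:periodic}
Almost surely, the map $F:V\to(\R^k,\|\cdot\|)$ satisfies \textup{(C1)}, \textup{(C2)} and \textup{(C3)}.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
Apply Proposition~\ref{prop:gradient} to $\xi\cdot F/\|\xi\|_*$ for each non-zero rational $\xi$. By continuity, almost surely $\max_{y\sim x}\xi\cdot(F(y)-F(x))=\|\xi\|_*$ for all $x\in V$ and $\xi\in\R^k$. This is an equality of support functions, so
\[
K=\operatorname{conv}\{F(y)-F(x):y\sim x\}\qquad\text{for every }x\in V.
\]
This proves (C1), and shows that $K$ has at most $D$ extreme points.

Let $\Lambda$ be the group generated by the extreme points. By (C1) and the symmetry of $K$, we have $F(V)+\Lambda=F(V)$. Since $F$ is proper, its fibres are finite and $F(V)$ has finitely many points in each bounded set. So $\Lambda$ is discrete. It spans $\R^k$ and is therefore a lattice, and $F(V)/\Lambda$ is finite. This proves (C2).

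Given $x,y\in V$, write $F(x)-F(y)=\sum_et_ee$, where $e$ ranges over the extreme points, $t_e\ge0$ and $\sum_et_e=\|F(x)-F(y)\|$. Starting from $y$, use (C1) to take $\lfloor t_e\rfloor$ steps with increment $e$ for each $e$. We arrive at a vertex $x'$ with $d(y,x')\le\|F(x)-F(y)\|$ and $\|F(x')-F(x)\|\le D$. Hence
\[
\rho(x)\le\max\{d(x,x'):\|F(x')-F(x)\|\le D\},
\]
which is finite by properness. This proves (C3).
\end{proof}

\subsection{Consequences for growth and diffusivity}

\begin{lemma}\label{lem:ergodic}
Almost surely, $r^{-k}\,\#B(o,r)$ has a positive finite limit, and $\max_{B(o,r)}\rho=o(r)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ergodic}]
Write $V_p=F^{-1}(p)$, and apply \eqref{eq:palm} with the fibres as blocks and with $T$ a translation by an element of $\Lambda$. Under the law biased by $1/\#V_0$, the field $(\#V_v,\max_{V_v}\rho)_{v\in\Lambda}$ is stationary, and $\#V_0$ is integrable. We use Wiener's ergodic theorem \cite[Chapter~6]{Krengel} in the following form: if $A\subseteq\R^k$ is a convex body, the averages of an integrable stationary field over $\Lambda\cap rA$ converge almost surely to its conditional mean given the invariant events.

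It follows that $r^{-k}\sum_{v\in\Lambda\cap rK}\#V_v$ has a positive finite limit. The same holds from every root, and so for each of the finitely many cosets making up $F(V)$. The first claim follows because
\[
F^{-1}\bigl((r-\rho(o))K\bigr)\subseteq B(o,r)\subseteq F^{-1}(rK)\qquad\text{for }r\ge\rho(o).
\]

For $m\in\N$, call $v\in\Lambda$ good if $\rho\le m$ on $V_v$. On the event that $0$ is good, which occurs for all large $m$, the good points almost surely have positive limiting density in $rA$ for every rational box $A$. So every point of $rK$ is within $o(r)$ of a good point. Thus for each $y\in B(o,r)$ there is an $x$ with $\rho(x)\le m$ and $d(x,y)\le\|F(x)-F(y)\|+m=o(r)$, uniformly in $y$. Since $\rho$ is $2$-Lipschitz, the second claim follows.
\end{proof}

\begin{lemma}\label{lem:clt}
Parts (2) and (3) of Corollary~\ref{cor:walk} hold for the map $F:V\to\R^k$.
\end{lemma}

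\begin{proof}[Proof of Lemma~\ref{lem:clt}]
By John's theorem there is a Euclidean norm with $|v|\le\|v\|\le\sqrt k\,|v|$. The increments of the martingale $F(X_n)$ have norm at most $1$ and vanish with conditional probability at least $1/2$. So $\mathbf E_x\|F(X_n)-F(x)\|^2\le kn/2$, and part (2) follows from the definition of $\rho$.

Let $\Sigma(x)$ be the covariance matrix of the increment of $F$ in one step from $x$. It is bounded and equivariant, and it is positive definite by (C1). By the ergodic theorem along the walk, $n^{-1}\sum_{j<n}\Sigma(X_j)$ converges almost surely to the positive definite matrix $\E[\pi(o)\Sigma(o)]/\E\pi(o)$. The functional central limit theorem for martingales with bounded increments, applied conditionally on the marked graph, gives part (3).
\end{proof}

\subsection{Identifying the harmonic map}\label{sec:identify}

It remains to show that there are no other Lipschitz harmonic functions. The strategy of passing to a scaling limit and then using a Liouville theorem is that of Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}. See \cite{BCH2} for Liouville theorems under non-negative curvature proved by coupling.

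\begin{lemma}\label{lem:liouville}
Almost surely, every Lipschitz harmonic function on $G$ has the form $\xi\cdot F+a$ with $\xi\in\R^k$ and $a\in\R$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:liouville}]
Fix a realization for which the conclusions above hold. Let $u$ be Lipschitz and harmonic, with $u(o)=0$. By Lemma~\ref{lem:ergodic},
\[
|u(x)-u(y)|\le\Lip(u)\|F(x)-F(y)\|+o(r)\qquad\text{uniformly over }x,y\in B(o,r).
\]
By the Arzel\`a--Ascoli argument, there are a Lipschitz function $\varphi$ on $\R^k$ and a sequence of integers $r\to\infty$ along which
\[
\max\bigl\{|u(x)/r-\varphi(F(x)/r)|:\|F(x)\|\le Ar\bigr\}\to0\qquad\text{for every }A<\infty .
\]
The processes $u(X_{\lfloor r^2t\rfloor})/r$ are martingales, bounded in $L^2$ for each $t$. By Lemma~\ref{lem:clt}, $\varphi(W_t)$ is therefore a martingale for a non-degenerate Brownian motion $W$. So $\varphi$ is harmonic after a linear change of variables. Being Lipschitz, it is linear. Subtracting $\varphi\circ F$ from $u$, we may assume that $\varphi=0$, and we must show that $u$ is constant.

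Let $x\sim y$ and $n=r^2$. With the coupling of Lemma~\ref{lem:coupling},
\[
|u(x)-u(y)|\le\E\bigl[|u(X_n)|+|u(Y_n)|;\ \tau>n\bigr].
\]
We treat the first term, the second being the same. Constants $C$ do not depend on $A\ge1$ or $r$. The event $\|F(X_n)\|\le Ar$ contributes at most $o(r)\,\P(\tau>n)=o(1)$. Off this event, (C3) gives $|u(X_n)|\le C\|F(X_n)\|\le C\|F(X_n)\|^2/(Ar)$. As the coupling is Markovian, optional stopping gives
\[
\E\bigl[\|F(X_n)\|^2;\ \tau>n\bigr]\le\E\|F(X_{n\wedge\tau})\|^2\le C\bigl(1+\E[n\wedge\tau]\bigr)\le Cr .
\]
Hence $|u(x)-u(y)|\le C/A$ for every $A$, and $u(x)=u(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:walk}]
By Lemma~\ref{lem:liouville}, the map $\xi\mapsto\xi\cdot F$ is an isometry from $(\R^k,\|\cdot\|_*)$ onto $H$. Its adjoint identifies $H^*$ with $(\R^k,\|\cdot\|)$, and the harmonic map of $G$ with $F$. The theorem is now Proposition~\ref{prop:periodic}, and the corollary follows from Lemmas~\ref{lem:ergodic} and~\ref{lem:clt}. Both statements are trivial when $G$ is finite.
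\end{proof}

\section{Proofs for finite and transitive graphs}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that for each $n$ the pair $(G_n,A_n)$ is a counterexample with $M=n$, and let $o_n$ be uniform in $A_n$. Since degrees are bounded, a subsequence of $(G_n,o_n)$ converges in law, in the local topology, to some $(G,o)$. Curvature is a local condition, so $G$ has non-negative curvature. For transports between neighbours that are bounded by $1$, the mass-transport principle for $(G_n,o_n)$ holds up to an error $\#\partial A_n/\#A_n\to0$. So $(G,o)$ is unimodular.

By Theorem~\ref{thm:main}, there is an $m$ such that, with probability greater than $1-\eps$, the graph $G$ is a crystal with $\rho(o)\le m$. There are finitely many possible balls of radius $R(m)$. Hence for large $n$ in the subsequence, with probability greater than $1-\eps$, the ball $B(o_n,R(m))$ is isomorphic to the ball around a vertex of a crystal at which $\rho\le m$. For $n\ge m$ this contradicts the choice of $(G_n,A_n)$.
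\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transitive}]
A transitive graph of non-negative curvature is amenable and hence unimodular; see \cite[Section~2]{BHM} and \cite{SW}. So $G$ is a crystal by Theorem~\ref{thm:main}. The function $\rho$ is invariant under automorphisms and is therefore constant, and $F(V)$ contains a lattice. This proves the first claim.

If $G$ is a Cayley graph of $\Gamma$, then $\Gamma$ acts on $H^*$ by affine isometries in such a way that $F$ intertwines the two actions. The linear parts permute the extreme points of the unit ball, so a finite-index subgroup $\Gamma_0$ acts by translations. The homomorphism $g\mapsto F(go)$ from $\Gamma_0$ to $H^*$ has finite kernel by (C2). Thus $\Gamma_0$ is a finitely generated group with finite commutator subgroup. Each of its generators then has a centralizer of finite index, so its centre has finite index, and $\Gamma$ is virtually abelian.
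\end{proof}

\end{document}
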